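\documentclass[a4paper,11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\fol}{{\mathcal F}}
\newcommand{\pslR}{{\rm PSL}\, (2,{\mathbb R})}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\FS}{\omega_{\rm FS}}
\newcommand{\Sing}{{\rm Sing}\,(\fol)}
\DeclareMathOperator{\BB}{BB}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[Fatou sets and harmonic currents]{An Ahlfors--Bers theorem and the support of harmonic currents for foliations on the projective plane}
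\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37F75; Secondary 32S65, 30F40.}

\begin{abstract}
Consider a foliation of degree $d\geq 2$ on $\CP^2$ whose singular points are hyperbolic, and let $J$ be the closure of the union of its separatrices. We prove that the complement of $J$ carries an invariant transverse metric of curvature~$-1$. We then show that the leaf space of the domain of discontinuity is a finite union of orbifolds of finite type, with total area at most $2\pi(d-1)(d+2)$. This bound is sharp. Finally, under an explicit open and dense condition on the eigenvalues, every non-algebraic leaf accumulates on all of $J$, and in particular on every singular point. As a consequence, the support of the harmonic current of a generic foliation is exactly $J$.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to establish, for generic holomorphic foliations on the complex projective plane $\CP^2$, the counterparts of the basic structure theorems for finitely generated Kleinian groups. For Riccati foliations such statements can be read off from the global holonomy group. This is how Alkateeb and Rebelo \cite{AR} produced harmonic currents supported on singular Levi-flats: the support is swept out by the limit set of a quasifuchsian group, and the dynamics away from it is that of the domain of discontinuity. They also stressed how little is known about supports of harmonic currents when no group is available.

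A generic foliation $\fol$ has only hyperbolic singular points and no invariant algebraic curve. Fornaess and Sibony \cite{FS} proved that it then carries a unique positive foliated harmonic current $T$ of mass one. Deroin, Dupont and Kleptsyn \cite{DDK} have since shown that $T$ is singular with respect to Lebesgue measure. These results neither locate the support of $T$ nor describe the dynamics outside it, and two opposite behaviours are known to persist under perturbation. In the open sets of foliations built by Loray and Rebelo \cite{LR}, all leaves are dense. Near the Jouanolou foliation, on the other hand, an open subset of $\CP^2$ is a bundle over a compact Riemann surface whose fibers are leaves. This is due to Alvarez and Deroin \cite{AD} in degree~$2$ and to Gehlawat \cite{Geh} in every degree.

Theorem~A below applies to every foliation with hyperbolic singular points. Each such point has two separatrices, which we regard as global leaves. Define the {\it Julia set} $J$ to be the closure of the union of all the separatrices, and the {\it Fatou set} to be $\Omega=\CP^2\setminus J$. Item~(a) justifies these names. The {\it domain of discontinuity} is the set of regular points lying on some transverse disc that meets every leaf in a finite set.

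\vspace{0.2cm}

\noindent {\bf Theorem A}. {\sl Let $\fol$ be a foliation of degree $d\geq 2$ on $\CP^2$ all of whose singular points are hyperbolic.
\begin{itemize}
\item[(a)] The Fatou set $\Omega$ carries a holonomy invariant transverse conformal metric of curvature $-1$. It is the largest saturated open set of regular points that carries a continuous invariant transverse conformal metric.

\item[(b)] For every component of $\Omega$, the developing map of this metric identifies the space of leaves with $\D/\Gamma$, where $\Gamma\subset\pslR$ is the monodromy group. The domain of discontinuity is the union of the components for which $\Gamma$ is discrete.

\item[(c)] The space of leaves $S$ of the domain of discontinuity is a union of at most $42(d-1)(d+2)$ hyperbolic orbifolds of finite type, and
$$
{\rm Area}\,(S)\leq 2\pi (d-1)(d+2) \, .
$$

\item[(d)] Suppose that a component of $\Omega$ is a disc bundle over a compact Riemann surface, the fibers being the leaves. Then this surface has genus $d(d+1)/2$, and equality holds in the area bound.
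\end{itemize}
}

\vspace{0.1cm}

Item~(a) plays the role of Montel's theorem and of the density of repelling cycles in the Julia set. It implies, for example, that the separatrices accumulate on every leaf whose holonomy group is not conjugate to a group of rotations. Item~(c) corresponds to the finiteness theorem of Ahlfors \cite{Ahl} and to the area inequality of Bers \cite{Bers}. In particular the group $\Gamma$ is never trivial, which is the analogue of Sullivan's theorem on wandering domains \cite{Sul}. Note that $(d-1)(d+2)$ is the intersection number of the normal and cotangent bundles of $\fol$. For a Riccati foliation on a Hirzebruch surface with $n+1$ invariant fibers, all of them simple, $2\pi$ times this intersection number is $4\pi(n-1)$, which is the bound of Bers for groups with $n$ generators. By \cite{AD} for $d=2$, and by the preprint \cite{Geh} for all $d$, the situation in item~(d) occurs on an open set of foliations. The area bound therefore cannot be improved.

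The closest earlier result is due to Ghys, G\'omez-Mont and Saludes \cite{GGS} and concerns non-singular transversely holomorphic foliations on compact manifolds. They define a Fatou set by the existence of suitable invariant normal vector fields, and prove that each of its wandering components has a leaf space of finite type. Asuke \cite{Asu} defines a Fatou set by an extension property of holonomy maps and constructs invariant metrics on it. In both works the Fatou set is tame by definition. In Theorem~A, tameness is deduced from the sole fact that an open set avoids the separatrices.

Our second theorem shows that, generically, $J$ behaves as a limit set. Recall that the Baum--Bott index of a singular point $p$ with eigenvalue ratio $\lambda$ is $\BB(p)=\lambda+\lambda^{-1}+2$. Consider the condition
\begin{equation}
\sum_{p\in I}\BB(p)\notin(-\infty,0] \quad \mbox{for every non-empty set $I$ of singular points.} \tag{$*$}
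\end{equation}

\noindent {\bf Theorem B}. {\sl For every $d\geq 2$, the foliations with hyperbolic singular points that satisfy~$(*)$ form an open dense set of full measure in the space of foliations of degree~$d$. This set contains the Jouanolou foliation. Each of its members $\fol$ has the following properties.
\begin{itemize}
\item[(a)] The closure of every non-algebraic leaf contains $J$, and hence all the $d^2+d+1$ singular points.

\item[(b)] Either $J=\CP^2$ and all non-algebraic leaves are dense, or $J$ is nowhere dense and is the boundary of each component of $\Omega$.

\item[(c)] If $\fol$ has no invariant algebraic curve, the support of its harmonic current is $J$.
\end{itemize}
}

\vspace{0.1cm}

Thus, for a generic foliation, Theorem~A describes the complement of the support of $T$. The problem of finding singular points in leaf closures goes back to Camacho, Lins Neto and Sad \cite{CLS}. Corr\^ea and Reis \cite{CR} recently obtained a lower bound for their number, linear in $d$, for foliations close to the Jouanolou foliation.

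One question is left open. We do not know whether components of $\Omega$ with non-discrete $\Gamma$ exist, nor whether there are only finitely many of them. They would include the analogues of Siegel discs and Herman rings.

The paper is organized as follows. Section~\ref{basics} collects local facts. Section~\ref{indices} contains the main tool, Proposition~\ref{index}. It says that the Baum--Bott indices in a component of the complement of a suitable invariant set add up to a non-positive real number, and that an invariant hyperbolic metric exists when the sum is zero. To prove it we glue local Poincar\'e metrics and correct the result by solving an elliptic equation. Formally, this is the Hermite--Einstein equation for the Higgs bundle $N_\fol^{-1/2}\oplus N_\fol^{1/2}$, and the inequality is modelled on Simpson's Bogomolov--Gieseker inequality \cite{Sim}. The construction of transverse hyperbolic metrics from positivity of the conormal bundle is due to Touzet \cite{Tou}, and the gluing of transverse potentials near an invariant set appears in the work of Brunella \cite{Bru2}.

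Theorem~B is proved in Section~\ref{closures}, and items (a) and~(b) of Theorem~A in Section~\ref{components}. The area inequality occupies Section~\ref{area}. There we follow the cohomological method of Ahlfors and Bers, which was adapted to foliations in \cite{GGS} in the case of quadratic differentials.

\vspace{0.2cm}

\noindent {\bf Terminology}. A singular point is {\it hyperbolic} if its two eigenvalues are non-zero and their ratio is not real. Leaves are those of the regular part of $\fol$. A set is {\it invariant} if its regular points form a union of leaves. Poincar\'e metrics have curvature $-1$ and are taken component by component. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to positive multiplicative constants, and $\FS$ is the Fubini--Study form.

\section{Hyperbolic singularities and transverse metrics}\label{basics}

From now on, $\fol$ is as in Theorem~A. We refer to \cite{Bru} and \cite{IY} for the standard facts recalled here. The normal bundle of $\fol$ is $N=N_\fol=\mathcal{O}(d+2)$ and its cotangent bundle is $T^*_\fol=\mathcal{O}(d-1)$. There are $d^2+d+1$ singular points, and their Baum--Bott indices add up to $(d+2)^2$. Every invariant algebraic curve contains a singular point, so algebraic leaves are separatrices. Flow boxes have coordinates $(w,z)$, with plaques $\{z={\rm const}\}$.

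Each singular point $p$ is the center of a bidisc $B_p=\{|x|<1,\,|y|<1\}$ on which $\fol$ is generated by $x\partial/\partial x+\lambda y\partial/\partial y$, with $\lambda\notin\R$. We take these bidiscs pairwise disjoint. On $B_p^*=B_p\setminus\{xy=0\}$ the foliation is defined by the closed form $\alpha=dy/y-\lambda\,dx/x$, and it has the first integral
$$
\pi_p=\log y-\lambda\log x : B_p^*\longrightarrow E_p=\C/2\pi i(\Z+\lambda\Z) \, .
$$
Each fiber of $\pi_p$ is parametrised by a sector in the plane of $\log x$. It is therefore connected, and its closure contains both axes. The holonomy maps of the axes have multipliers $e^{2\pi i\lambda}$ and $e^{2\pi i/\lambda}$, whose moduli differ from~$1$. If $K$ is a closed invariant set, then $K\cap B_p^*=\pi_p^{-1}(K_p)$ for a closed subset $K_p$ of the elliptic curve $E_p$.

\begin{defi}
A closed invariant set is {\it full} if it is non-empty and contains both separatrices of each singular point that it contains.
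\end{defi}

The set $J$ is full. The assumption $d\geq 2$ enters through the next lemma.

\begin{lemma}\label{notalgebraic}
A full set is not contained in an algebraic curve.
\end{lemma}

\begin{proof}
Otherwise the set is itself an invariant curve $C=\{F=0\}$, with $F$ reduced. It has a node at each singular point of $\fol$ lying on it, and it is smooth elsewhere. Let $\omega$ be the $N$-valued $1$-form defining $\fol$. Then $\omega/F$ is a logarithmic form with values in $N(-C)$, whose residue vanishes nowhere on the normalisation of $C$. Hence $C$ has degree $d+2$ and $\omega/F$ is an ordinary logarithmic form. Such forms are closed \cite{Del}, so $\fol$ has local holomorphic first integrals away from $C$. This is impossible at a hyperbolic singular point. Thus $C$ has $d^2+d+1$ nodes. However, a reduced curve of degree $d+2$ has at most $(d+2)(d+1)/2$ nodes, and this number is smaller when $d\geq 2$.
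\end{proof}

A {\it transverse metric} on an open set, which may contain singular points, is a smooth Hermitian metric on $N$. We write it as a semi-positive form
$$
\eta=e^{\varphi}\,i\,\omega\wedge\overline{\omega} \, ,
$$
where $\omega$ is a local holomorphic $1$-form with isolated zeros defining $\fol$. The form $R(\eta)=\ddb\varphi$ does not depend on $\omega$, and $-R(\eta)/2\pi$ is the Chern form of the metric. We call $\eta$ {\it hyperbolic} if $R(\eta)=\eta$. In this case $\eta$ is closed. Taking $\omega=dz$ in a flow box, we see that $\varphi$ depends only on $z$ and satisfies $\varphi_{z\overline z}=e^\varphi$. In other words, $\eta$ is the area form of a holonomy invariant metric of curvature $-1$.

For an arbitrary transverse metric, set $G(\eta)=\ddb\eta-R(\eta)\wedge\eta$. In a flow box, $G(\eta)=i\partial\varphi\wedge\db\varphi\wedge\eta$, so that $G(\eta)\geq0$ everywhere. Since $\eta\wedge\eta=0$, we have
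\begin{equation}\label{identity}
R(\eta)^2-2\,\ddb\eta=(R(\eta)-\eta)^2-2\,G(\eta) \, .
\end{equation}

A connection on $N$ is a {\it Bott connection} if, in flow boxes, its connection form $\theta$ in the frame $\partial/\partial z$ is a smooth multiple of $dz$. This implies $d\theta\wedge d\theta=0$. The Chern connection of an invariant metric is a Bott connection, and Bott connections can be glued by partitions of unity. Suppose that a smooth connection of type $(1,0)$ on $B_p$ is a Bott connection outside a small closed ball around $p$. Then, by the localisation formula of Baum and Bott \cite{BaumBott},
\begin{equation}\label{baumbott}
\int_{B_p}(-i\,d\theta)^2=4\pi^2\BB(p) \, .
\end{equation}

We also need to compare Poincar\'e metrics near an arbitrary closed subset of the plane.

\begin{lemma}\label{poincare}
Let $U\subset\C$ be an open set omitting at least two points, let $\Sigma\subset\C$ be a bounded domain, and assume that $A=\Sigma\setminus U$ is not empty. Denote by $\rho_U$ and $\rho$ the Poincar\'e densities of $U$ and of $\Sigma\setminus A$. Set $u=2\log(\rho/\rho_U)\geq0$ and $\delta(z)={\rm dist}\,(z,A)$. Let $\Sigma'\Subset\Sigma$ be a disc.
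\begin{itemize}
\item[(i)] On $\Sigma'\setminus A$, for $\delta$ small, we have $1/(\delta\log(1/\delta))\lesssim\rho\lesssim1/\delta$.
\item[(ii)] On $\Sigma'\setminus A$, the function $u+|\nabla u|/\rho$ tends to zero with $\delta$, and its product with $\rho^2$ is integrable.
\item[(iii)] If $\Sigma'\setminus A$ is not empty and $\rho^2$ is integrable on it, then $A\cap\Sigma'$ is discrete.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), compare $\Sigma\setminus A$ with the disc of radius $\delta(z)$ about $z$, and with a large disc punctured at a point of $A$ nearest to $z$.

For (ii), let $\tau(z)$ be the $\rho_U$-distance from $z$ to $U\setminus\Sigma$. The ball of radius $\tau(z)$ about a lift of $z$ to the universal covering of $U$ is mapped into $\Sigma\setminus A$. The Schwarz lemma then gives $\rho/\rho_U\leq\coth(\tau/2)$. If $z$ tends to $a\in A$, then $\tau(z)\to\infty$, because $\rho_U$ dominates the complete Poincar\'e metric of $\C\setminus\{a,a'\}$ for any other point $a'\notin U$. Hence $u$, extended by zero to $A$, is continuous on $\Sigma$. Away from $A$ it satisfies
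$$
\nabla^2u=2(e^u-1)\rho_U^2\geq0 \, .
$$
Therefore $u$ is subharmonic on $\Sigma$. It is bounded on $\Sigma'$ and its Riesz mass there is finite, so $u\rho^2$ is integrable on $\Sigma'\setminus A$. Now suppose $\tau(z)\geq2$. On the hyperbolic unit ball about a lift of $z$, the function $u$ is a non-negative solution of a linear equation $\Delta_{\rm hyp}u=Vu$, where $V$ is bounded by a universal constant. Harnack's inequality and the interior gradient estimate give $|\nabla u|\lesssim u\rho_U$ at $z$. The points of $\Sigma'\setminus A$ with $\tau<2$ lie in a compact subset of $\Sigma\setminus A$, and (ii) follows.

For (iii), let $P(z)=\frac1{2\pi}\int_{\Sigma'\setminus A}\log|z-\zeta|\,\rho(\zeta)^2$, the integral being taken for Lebesgue measure. This function is bounded above on $\Sigma'$. Since $\nabla^2\log\rho=\rho^2$, the function $P-\log\rho$ is harmonic on $\Sigma'\setminus A$, and it tends to $-\infty$ at $A$. Given the value $-\infty$ on $A$, it becomes a subharmonic function on $\Sigma'$. By (i), its Lelong number is at least~$1$ at each point of $A\cap\Sigma'$. Such points form a discrete set.
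\end{proof}

\section{Baum--Bott indices in the complement of an invariant set}\label{indices}

This section is devoted to the following statement.

\begin{prop}\label{index}
Let $W$ be a connected component of the complement of a full set. Then $\sum_{p\in W}\BB(p)$, the sum being over the singular points in $W$, is a non-positive real number. If it is zero, then $W$ carries a hyperbolic transverse metric $\eta$. Moreover $\eta\asymp\eta_0$, where $\eta_0$ is the metric constructed below.
\end{prop}

Set $K=\CP^2\setminus W$. This is again a full set. The bidisc $B_p$ is contained in $W$ if $p\in W$. It is contained in $K$ if $p\notin\overline W$, and such points play no role.

\subsection{A model metric}
Cover $\CP^2$ by the balls $\{|x|^2+|y|^2<1/e\}\subset B_p$ and by finitely many flow boxes. Let $\{\chi_j\}$ be a subordinate partition of unity, so that $\chi_p=1$ near each singular point $p$. On the part of $W$ lying in each of these open sets, we choose a transverse metric $\eta_j$ as follows.
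\begin{itemize}
\item[(1)] In a flow box with transversal $\Sigma$, the set $K$ is the union of the plaques over a closed set $A\subset\Sigma$. Take the Poincar\'e area form of $\Sigma\setminus A$.
\item[(2)] If $p\in K$ and $K_p\neq\emptyset$, take the pull-back by $\pi_p$ of the Poincar\'e area form of $E_p\setminus K_p$.
\item[(3)] If $p\in K$ and $K_p=\emptyset$, so that $W\cap B_p=B_p^*$, take
$$
\eta_p=\frac{i\,\alpha\wedge\overline\alpha}{2s^2}\, ,\qquad \mbox{where}\quad s=-\log|y|-|\lambda|\log|x| \, .
$$
Here $R(\eta_p)=2i\,\partial s\wedge\db s/s^2\geq 0$.
\item[(4)] If $p\in W$, take any transverse metric on $B_p$.
\end{itemize}
Write $\eta_j=e^{\varphi_j}\,i\,\omega\wedge\overline\omega$. Let $\eta_0$ be the transverse metric on $W$ with weight $\varphi_0=\sum\chi_j\varphi_j$, and set $R_0=R(\eta_0)$.

Let $q$ be a regular point of $\partial W$. Choose a flow box $V$ around $q$, let $\eta_V$ be its metric of type~(1), and set $\kappa_V=\eta_V+\FS$. A smooth function $u$, defined on $W$ near $q$, will be called {\it negligible at $q$} if, in some neighborhood of $q$, the quantity $|u|+|du|+|\partial\db u|$ tends to zero at $K$ and is integrable. Norms and volume are those of $\kappa_V$. Negligible functions are stable under sums and under multiplication by smooth functions on $\CP^2$.

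\begin{lemma}\label{negligible}
If $q$ lies in the support of $\chi_j$, then $u_j=\log(\eta_j/\eta_V)$ is negligible at~$q$. Consequently, near $q$,
\begin{equation}\label{nearregular}
\eta_0=e^u\eta_V\quad\mbox{and}\quad R_0=\eta_V+\ddb u\, ,\qquad\mbox{with $u=\sum\chi_ju_j$ negligible.}
\end{equation}
\end{lemma}

\begin{proof}
In cases (1) and (2), there is a submersive first integral near $q$ under which $W$ corresponds to an open set $U\subset\C$ and $\eta_j$ to the Poincar\'e form of $U$. This is clear in case~(1). In case~(2) with $q\in B_p^*$, lift $\pi_p$ to the universal covering of $E_p$. In case~(2) with $q$ on the axis $\{y=0\}$, use $z=yx^{-\lambda}$, and let $U$ be the preimage of $E_p\setminus K_p$ under the covering $\log:\C^*\to E_p$. The other axis is symmetric.

Now compare both $\eta_j$ and $\eta_V$ with the metric of type~(1) of a smaller flow box around $q$. Each comparison produces a function $u(z)$ as in Lemma~\ref{poincare}. For such a function $|du|\asymp|\nabla u|/\rho$ and $|\partial\db u|\asymp u$, while the volume form of $\kappa_V$ is comparable to $\rho^2$ times Lebesgue measure. So $u$ is negligible by Lemma~\ref{poincare}(ii).

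In case (3), suppose that $q$ lies on $\{y=0\}$, and set $z=yx^{-\lambda}$ and $\ell=-\log|z|$. Then $\alpha=dz/z$ and $s=\ell+g$, with $g$ smooth near $q$. Thus $\eta_p$ is the Poincar\'e form of the punctured unit disc multiplied by $(1+g/\ell)^{-2}$. The Poincar\'e form has just been treated. The function $\log(1+g/\ell)$ is negligible because $d\ell/\ell$ is bounded, $\partial\db\ell=0$, and the volume is finite near $q$. On the other axis, take $z=xy^{-1/\lambda}$. Then $\alpha=-\lambda\,dz/z$ and $s=|\lambda|(\ell+g)$, and the argument is the same.
\end{proof}

For each singular point $p\in K$, set $t=-\log(|x|^2+|y|^2)$ and $\psi_p=-\log t$. Note that $t>1$ on the support of $\chi_p$, and that
\begin{equation}\label{psi}
\ddb\psi_p=i\partial\psi_p\wedge\db\psi_p+t^{-1}\,\ddb\log(|x|^2+|y|^2)>0 \, .
\end{equation}
For a large constant $C$, consider on $W$ the closed form
$$
\kappa=R_0+\sum_{p\in K}\ddb(\chi_p\psi_p)+C\,\FS \, .
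$$
Once $\kappa$ is known to be positive, norms and $L^p$ spaces will refer to it. The trace of a $(1,1)$-form $\sigma$ is defined by $2\sigma\wedge\kappa=(\tr\sigma)\kappa^2$. We set
$$
\Delta f=\tr(\ddb f)\, ,\qquad a=\tr\eta_0\, ,\qquad b=\tr R_0 \, .
$$
The function $a$ is non-negative and vanishes only at the singular points in $W$.

\begin{lemma}\label{kahler}
For $C$ large, $\kappa$ is a complete K\"ahler form of infinite volume on $W$, and $\kappa\gtrsim\FS$. The functions $a$ and $b$ are bounded, and they are bounded below by a positive constant outside a compact subset of $W$. The form $R_0-\eta_0$ is bounded and integrable.
\end{lemma}

\begin{proof}
Near the singular points in $K$, the three terms defining $\kappa$ are semi-positive. Near a regular point of $\partial W$, formula~(\ref{nearregular}) gives $R_0\geq\frac12\eta_V-\frac12\FS$. By compactness, $\kappa\gtrsim\FS$ on $W$ for $C$ large. It then follows from~(\ref{nearregular}) that $\kappa\asymp\kappa_V$ near each regular point of $\partial W$, and that the assertions on $a$, $b$ and $R_0-\eta_0$ hold there. Let us check them near a singular point $p\in\partial W$.

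In case (2) we have $R_0=\eta_0=\eta_p\leq\kappa$ near $p$, so $a=b$ is bounded. The Poincar\'e metric of $E_p\setminus K_p$ dominates a flat metric, whence $\eta_p\gtrsim i\alpha\wedge\overline\alpha$. The form $\alpha$ takes the value $1-\lambda\neq0$ on the vector $x\partial/\partial x+y\partial/\partial y$, and this vector has bounded length for $\ddb\psi_p+C\FS$. Hence $a$ is bounded below.

In case (3), we work in the region $|y|\leq|x|$, the other one being symmetric, and use the coordinates $x$ and $m=y/x$. Then $s\asymp t+\log(1/|m|)$ and
$$
\alpha=(1-\lambda)\frac{dx}x+\frac{dm}m\, ,\qquad -2\,\partial s=(1+|\lambda|)\frac{dx}x+\frac{dm}m \, .
$$
Since $t=-\log|x|^2-\log(1+|m|^2)$, formula (\ref{psi}) yields
$$
\kappa\asymp\frac1{t^2}\left|\frac{dx}x\right|^2+\left(\frac1{s^2}+\frac{|m|^2}t\right)\left|\frac{dm}m\right|^2 .
$$
It follows that $|\alpha|^2\asymp|\partial s|^2\asymp t^2+\min(s^2,t/|m|^2)\asymp s^2$. Thus $a\asymp b\asymp1$, and $\partial\log s$ is bounded. Furthermore $\kappa$ is dominated by a product of cusp metrics in $x$ and $m$, so its volume is finite near $p$. Hence $R_0-\eta_0$ is bounded and integrable there.

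A divergent path of finite length in $W$ would converge to a point of $\partial W$. This point cannot be regular, since Poincar\'e metrics are complete. It cannot be a singular point $p$ either, since $\psi_p$ tends to $-\infty$ at $p$ whereas $d\psi_p$ is bounded by~(\ref{psi}). So $\kappa$ is complete.

Suppose finally that the volume is finite. By Lemma~\ref{poincare}(iii), the set $K$ reduces to a single plaque near each regular point of $\partial W$. Then $\overline W\setminus\Sing$ is open and closed in $\CP^2\setminus\Sing$, so $K=\partial W$. Hence $K\setminus\Sing$ is a closed curve in $\CP^2\setminus\Sing$. By the theorems of Remmert--Stein and Chow, $K$ is an algebraic curve. This contradicts Lemma~\ref{notalgebraic}.
\end{proof}

\begin{lemma}\label{connection}
There is a smooth $(1,0)$-form $\beta_0$ on $W$, with $\beta_0$ and $d\beta_0$ in $L^2$, such that $\theta=\partial\varphi_0-\beta_0$ defines a Bott connection outside small closed balls around the singular points in $W$.
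\end{lemma}

\begin{proof}
In cases (1) and (2), let $\theta_j=\partial\varphi_j$. In case~(3), let $\theta_p$ be the Chern connection of the invariant metric $i\alpha\wedge\overline\alpha$, so that $\partial\varphi_p-\theta_p=-2\,\partial\log s$. In case~(4), let $\theta_p$ be a smooth connection of type $(1,0)$ that is a Bott connection outside a small closed ball around $p$. Put $\theta=\sum\chi_j\theta_j$. Then
$$
\beta_0=\sum\varphi_j\,\partial\chi_j+\sum\chi_j(\partial\varphi_j-\theta_j) \, .
$$
The first sum vanishes near the singular points. Near a regular point of $\partial W$ it equals $\sum u_j\,\partial\chi_j$, so it is bounded and integrable together with its differential, by Lemma~\ref{negligible}. In the second sum, the terms of type~(4) have compact support in $W$. By the two preceding proofs, the terms of type~(3) are bounded together with their differentials, and they are supported on sets of finite volume.
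\end{proof}

\subsection{Correcting the metric}
We look for a metric $\eta=e^f\eta_0$ such that $R(\eta)-\eta$ has trace zero. We will use the pointwise identity
\begin{equation}\label{hodge}
\sigma\wedge\sigma=\tfrac12\left((\tr\sigma)^2-|\sigma|^2\right)\kappa^2
\end{equation}
for a real $(1,1)$-form $\sigma$, where $|\sigma|^2$ is the sum of the squares of its eigenvalues. For the elliptic theory, see \cite{GT}.

\begin{lemma}\label{equation}
The equation $\Delta f=ae^f-b$ has a smooth bounded solution on $W$ such that $f$, $\partial f$ and $\partial\db f$ belong to $L^2$.
\end{lemma}

\begin{proof}
Choose a compactly supported smooth function $g$ such that $\Delta g+b\leq0$ near the zeros of $a$. For a large constant $c$, the function $g+c$ is a positive bounded supersolution on $W$. Let $\{W_n\}$ be an exhaustion of $W$ by smooth relatively compact domains. The function on $W_n$ with zero boundary values and Laplacian equal to $\sup|a-b|$ is a non-positive subsolution. Hence the equation has a solution $f_n\leq g+c$ on $W_n$ that vanishes on $\partial W_n$. Multiplying by $f_n$ and integrating against $\kappa^2$, we obtain
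\begin{equation}\label{energy}
\int|\partial f_n|^2+\int a\,(e^{f_n}-1)f_n=\int(b-a)f_n\leq M_n\,\|b-a\|_{L^1}\, ,
\end{equation}
where $M_n=\sup|f_n|$. Both integrands on the left are non-negative.

We claim that $M_n$ is bounded. If not, pass to a subsequence with $\min f_n=-M_n\to-\infty$. At a minimum point we have $b\leq ae^{-M_n}$. By Lemma~\ref{kahler}, these points stay in a fixed compact subset of $W$. The functions $f_n+M_n$ are non-negative, have uniformly bounded Laplacians, and vanish somewhere in this compact set. Since $W$ is connected, Harnack's inequality shows that they are uniformly bounded on every compact subset of $W$. Dividing~(\ref{energy}) by $M_n$ and applying Fatou's lemma, we get $\int_W a\leq\|b-a\|_{L^1}<\infty$. This is impossible, because $W$ has infinite volume and $a$ is bounded below outside a compact set. The claim is proved.

By interior estimates, a subsequence of $\{f_n\}$ converges to a smooth bounded solution $f$. Inequality~(\ref{energy}) shows that $f$ and $\partial f$ are in $L^2$. Then $\Delta f=a(e^f-1)+a-b$ is in $L^2$ as well. Set $\sigma=\ddb f$. By completeness there are compactly supported cutoff functions $\chi$, increasing to $1$, with $|d\chi|\leq1$. Stokes' formula gives $\int\chi^2\sigma\wedge\sigma=-2\int\chi\,d\chi\wedge i\db f\wedge\sigma$. In view of~(\ref{hodge}),
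$$
\|\chi\sigma\|_{L^2}^2\lesssim\|\Delta f\|_{L^2}^2+\|\partial f\|_{L^2}\,\|\chi\sigma\|_{L^2} \, .
$$
Therefore $\sigma\in L^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{index}]
Let $f$ be given by Lemma~\ref{equation}. Set $\eta=e^f\eta_0$, $\varphi=\varphi_0+f$, $R=R(\eta)$ and $\beta=\beta_0+\partial f$. Then $\tr(R-\eta)=0$ and $\eta$ is bounded. The forms $R-\eta$, $\beta$ and $d\beta$ belong to $L^2$.

The connection of Lemma~\ref{connection} is $\theta=\partial\varphi-\beta$. Put $R'=-i\,d\theta=R+i\,d\beta$. The form $R'\wedge R'$ is supported in the small balls around the singular points in $W$, and its integral is $4\pi^2\sum_{p\in W}\BB(p)$ by~(\ref{baumbott}). Outside these balls, $\theta$ is a multiple of $dz$ in flow boxes, so that
$$
\partial\eta=\beta\wedge\eta\qquad\mbox{and}\qquad G(\eta)=i\,\beta\wedge\overline\beta\wedge\eta \, .
$$
Hence $\gamma=\partial\eta-\beta\wedge\eta$ has compact support, and the right-hand side of~(\ref{identity}) is integrable. Since $\ddb\eta=-i\,d\partial\eta$, we have
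$$
R^2-2\,\ddb\eta=R'\wedge R'-i\,d\big[\beta\wedge(R+R'-2\eta)-2\gamma\big] \, .
$$
The $3$-form in brackets is integrable, because $R+R'-2\eta=2(R-\eta)+i\,d\beta$ is in $L^2$. Its differential is integrable too, by~(\ref{identity}). Gaffney's theorem \cite{Gaf} states that, on a complete oriented Riemannian $n$-manifold, $\int d\xi=0$ for every smooth $(n-1)$-form $\xi$ such that $\xi$ and $d\xi$ are integrable. Combining this with (\ref{identity}) and~(\ref{hodge}), we find
$$
4\pi^2\sum_{p\in W}\BB(p)=-\frac12\int_W|R-\eta|^2\,\kappa^2-2\int_WG(\eta) \, .
$$
Both terms on the right are real and non-positive. If the sum vanishes, then $R=\eta$.
\end{proof}

\section{Closures of leaves and Theorem~B}\label{closures}

We first check that the hypotheses of Theorem~B are generic.

\begin{lemma}\label{generic}
The foliations of degree $d$ with hyperbolic singular points that satisfy~$(*)$ form an open dense set of full measure, which contains the Jouanolou foliation.
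\end{lemma}

\begin{proof}
The foliations of degree $d$ with non-degenerate singular points form a connected Zariski-open set $\mathcal N$. It contains the Jouanolou foliation \cite{Jou}, whose symmetries permute the singular points transitively. All its Baum--Bott indices are therefore equal to $(d+2)^2/(d^2+d+1)$, a number in $(0,4)$. Now a non-degenerate singular point fails to be hyperbolic exactly when its index lies in $(-\infty,0]\cup[4,\infty)$. So the Jouanolou foliation satisfies our conditions, which are clearly open.

The pairs $(\fol,I)$, with $\fol\in\mathcal N$ and $I$ a non-empty set of singular points, form a finite unramified covering of $\mathcal N$. The function $\sum_{p\in I}\BB(p)$ is holomorphic on it. Every component of the covering has a point over the Jouanolou foliation. If the function is constant on a component, its value is thus not a forbidden one. If it is not constant, it is real only on a proper real-analytic subset, which has measure zero.
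\end{proof}

\begin{proof}[Proof of Theorem~B]
In view of Lemma~\ref{generic}, only items (a), (b) and~(c) remain.

Let $L$ be a non-algebraic leaf. Consider the regular points of $\overline L$ near which $\overline L$ does not reduce to a single plaque, and let $K$ be the closure of this set. It is invariant. It is not empty, for otherwise $\overline L$ would be algebraic by the theorems of Remmert--Stein and Chow. If $K$ contains a singular point $p$, then $\overline L$ meets $B_p^*$. Thus $\overline L$ contains a fiber of $\pi_p$, and this fiber accumulates on both axes. Hence $K$ is full. By Proposition~\ref{index} and condition~$(*)$, no component of $\CP^2\setminus K$ contains a singular point. So $K$ contains all the singular points, and with them all the separatrices. This gives $J\subset K\subset\overline L$ and proves~(a).

If $J$ has an interior point, then every non-algebraic leaf meets $J$ by~(a), and so lies in $J$. Algebraic leaves are separatrices, whence $J=\CP^2$, and (a) shows that non-algebraic leaves are dense. Otherwise $J$ is nowhere dense. Let $W$ be a component of $\Omega$. Its boundary is a closed invariant subset of $J$. If $\partial W$ contained only algebraic leaves, it would lie in an algebraic curve $C$. Since $\CP^2\setminus C$ is connected, we would get $J\subset C$, contrary to Lemma~\ref{notalgebraic}. Hence $\partial W=J$ by~(a). This proves~(b).

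Finally, assume that there is no invariant algebraic curve. Every closed invariant set that contains a leaf supports a non-zero positive foliated harmonic current, see \cite{BS} and \cite{FS2}. Applying this to $J$ and using the uniqueness theorem of \cite{FS}, we see that the support of $T$ lies in $J$. Conversely, $T$ gives no mass to points, and in a flow box it is an average of plaques weighted by positive harmonic functions \cite{FS2}. Its support therefore contains a leaf, and by~(a) it contains $J$.
\end{proof}

\section{Components of the Fatou set}\label{components}

We now drop condition $(*)$ and turn to Theorem~A. Let $W$ be a component of $\Omega$. The set $J$ is full and $W$ contains no singular point, so the sum in Proposition~\ref{index} is empty. We obtain a hyperbolic transverse metric $\eta\asymp\eta_0$ on $W$. We keep the complete K\"ahler form $\kappa$ and the notation of Section~\ref{indices}. Since $a$ has no zeros, Lemma~\ref{kahler} gives
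\begin{equation}\label{trace}
\tr\eta\asymp1\quad\mbox{on $W$.}
\end{equation}

Local first integrals that are isometries for $\eta$ continue analytically to a holomorphic submersion $\mathcal D:\widetilde W\to\D$ on the universal covering of $W$. This developing map is equivariant under a representation of $\pi_1(W)$ in ${\rm Aut}\,(\D)\simeq\pslR$. We denote its image by $\Gamma$.

\begin{prop}\label{developing}
The map $\mathcal D$ is a smoothly trivial fibration over $\D$ with connected fibers. It identifies the space of leaves of $W$ with $\D/\Gamma$. If $\Gamma$ is discrete, $W$ is contained in the domain of discontinuity. Otherwise, $W$ is disjoint from it.
\end{prop}

\begin{proof}
On the $\kappa$-orthogonal complement of the tangent spaces to the leaves, we have $\eta=(\tr\eta)\,\kappa$. By~(\ref{trace}), a path orthogonal to the leaves has length comparable to the hyperbolic length of its image under $\mathcal D$. As $\kappa$ is complete, every smooth path in $\D$ has an orthogonal lift starting from any given point above its origin. Lifting the geodesics issued from a point in the image of $\mathcal D$ trivialises $\mathcal D$. Its fibers are connected because $\widetilde W$ is. They are therefore the leaves of $\widetilde W$, and the leaves of $W$ correspond to the orbits of $\Gamma$.

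If $\Gamma$ is discrete, a small disc in $\D$ meets each orbit in a finite set. If not, the closure of $\Gamma$ is a Lie group of positive dimension, whose identity component fixes at most one point of $\D$. Every other point is then non-isolated in its $\Gamma$-orbit, so every disc meets some orbit in an infinite set.
\end{proof}

To describe $\eta$ near $\partial W$, fix a transverse metric $\eta_*$ that is smooth on all of $\CP^2$, and set $h=\log(\eta/\eta_*)$.

\begin{lemma}\label{height}
The function $h$ has the following properties.
\begin{itemize}
\item[(i)] Near a regular point of $\partial W$, we have $(\delta\log(1/\delta))^{-2}\lesssim e^h\lesssim\delta^{-2}$, where $\delta$ is the transverse distance to $J$ in a flow box.
\item[(ii)] It tends to $+\infty$ at $\partial W$, and $\Delta h$ is bounded.
\item[(iii)] There are a compact set $Y\subset\CP^2\setminus\Sing$ and a constant $C$ such that the leaf through any point $q\in W$ contains a point $q'\in Y$ with $h(q')\leq h(q)+C$.
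\end{itemize}
\end{lemma}

\begin{proof}
For a point of $W$, the transverse distances to $J$ and to $\CP^2\setminus W$ agree. So (i) follows from~(\ref{nearregular}) and Lemma~\ref{poincare}(i). The function $\Delta h=\tr\eta-\tr R(\eta_*)$ is bounded, by~(\ref{trace}) and because $\kappa\gtrsim\FS$.

Let $p\in\partial W$ be singular. Since $\eta$ is invariant and the fibers of $\pi_p$ are connected, we can write $\eta=(g\circ\pi_p)\,i\alpha\wedge\overline\alpha$ on $W\cap B_p$, with $g$ a positive function on $E_p\setminus K_p$. An elliptic curve has no metric of curvature $-1$, so $K_p\neq\emptyset$ and $\eta_p$ is of type~(2). Now $\eta\asymp\eta_p\gtrsim i\alpha\wedge\overline\alpha$ near $p$, and every fiber of $\pi_p$ accumulates on $p$. Thus $g$ is bounded below by a positive constant. As $xy\,\alpha$ defines $\fol$ and has an isolated zero, on a small closed ball around $p$ we have
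$$
h=\log(g\circ\pi_p)-2\log|xy|+O(1) \, .
$$
Hence $h$ tends to $+\infty$ at $p$, which completes the proof of~(ii).

Choose $c\in\C$ such that $c$ and $c\lambda$ have positive real parts. The flow $(x,y)\mapsto(e^{c\tau}x,e^{c\lambda\tau}y)$, $\tau\geq0$, preserves the leaves and increases $|x|$ and $|y|$. It carries each point of $W$ in the ball to the boundary sphere, while $h$ increases at most by a constant. So (iii) holds with $Y$ the complement of the union of small open balls around the singular points.
\end{proof}

\section{The area inequality}\label{area}

Fix finitely many components $W_1,\ldots,W_n$ of $\Omega$ whose groups $\Gamma_1,\ldots,\Gamma_n$ are discrete. Let $S'$ be the disjoint union of the orbifolds $\D/\Gamma_j$. A tensor on $S'$ is a collection of $\Gamma_j$-invariant tensors on $\D$. For an integer $k\geq1$, let $\mathcal A_{k+1}$ be the space of holomorphic $(k+1)$-differentials on $S'$ whose hyperbolic norm is integrable for the hyperbolic area. We are going to bound its dimension.

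In a flow box, a section of $N^k$ has the form $v\,(\partial/\partial z)^k$. We call it {\it basic} if $v$ depends only on $z$. The transition functions between these frames are constant on plaques, so differentiation along the leaves, $d_\fol v=(\partial v/\partial w)\,dw$, is well defined away from $\Sing$. By Hartogs' theorem it gives a linear map
$$
d_\fol:H^0(\CP^2,N^k)\longrightarrow H^0(\CP^2,T^*_\fol\otimes N^k) \, .
$$
A basic section vanishes on the separatrices, since their multipliers do not have modulus~$1$. By Lemma~\ref{notalgebraic}, the map $d_\fol$ is therefore injective. Setting $m=k(d+2)$, we find that its cokernel $\mathcal H_k$ has dimension
\begin{equation}\label{dimension}
\dim\mathcal H_k=\binom{m+d+1}2-\binom{m+2}2=\frac{(2k+1)(d-1)(d+2)}2 \, .
\end{equation}
This space takes the place of the Eichler cohomology of a Kleinian group.

Let $\mathcal M_k$ be the space of smooth, compactly supported $(0,1)$-forms on $S'$ with values in $T_{S'}^k$. Pull back $\mu\in\mathcal M_k$ to $W_1\cup\cdots\cup W_n$ and extend it by zero. We get an $N^k$-valued $(0,1)$-form on $\CP^2$, still denoted by $\mu$. With respect to smooth metrics on $\CP^2$,
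\begin{equation}\label{mubound}
|\mu|\lesssim e^{(1-k)h/2}\quad\mbox{on each $W_j$.}
\end{equation}
In particular $\mu$ is bounded. In a flow box it has the form $\mu(z)\,d\overline z\otimes(\partial/\partial z)^k$, so it is a $\db$-closed current there. Being bounded, it is also $\db$-closed across the finite set $\Sing$. Since $H^1(\CP^2,N^k)=0$, there is a distributional section $v$ of $N^k$ with $\db v=\mu$.

In a flow box, $v$ is the sum of a holomorphic function of $(w,z)$ and of the Cauchy transform of $\mu(z)$. Hence, away from $\Sing$, the section $v$ is continuous and $d_\fol v$ is holomorphic. By Hartogs' theorem $d_\fol v$ extends to $\CP^2$. Its class in $\mathcal H_k$ does not depend on the choice of $v$, and we obtain a linear map
$$
\mathcal B_k:\mathcal M_k\longrightarrow\mathcal H_k \, .
$$
If $\mathcal B_k(\mu)=0$, we can subtract a holomorphic section from $v$ so that $d_\fol v=0$. Then $v$ is basic. In the next two lemmas we assume that this is the case. We denote by $\|v\|$ the norm of $v$ on $W_j$ with respect to $\eta$. It is constant on leaves.

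\begin{lemma}\label{growth}
For every $\varepsilon\in(0,1)$, we have $\|v\|\lesssim e^{\varepsilon h}$ on each $W_j$.
\end{lemma}

\begin{proof}
Take a small flow box around a regular point of $J$. Let $\Sigma$ be its transversal, let $A\subset\Sigma$ be the trace of $J$, and let $\Sigma'\Subset\Sigma$ be a concentric disc. By~(\ref{mubound}) and Lemma~\ref{height}(i), we have $|\mu|\lesssim(\delta\log(1/\delta))^{k-1}$. Therefore
$$
|\mu(\zeta)|\lesssim|\zeta-z_0|^{k-1-\varepsilon}\qquad\mbox{for all $\zeta\in\Sigma$ and $z_0\in A$.}
$$
Up to a holomorphic function, $v(z)$ equals $-\frac1\pi\int_\Sigma\mu(\zeta)(\zeta-z)^{-1}$. Insert the expansion
$$
\frac1{\zeta-z}=\sum_{l=0}^{k-1}\frac{(z-z_0)^l}{(\zeta-z_0)^{l+1}}+\frac{(z-z_0)^k}{(\zeta-z_0)^k(\zeta-z)} \, .
$$
All the resulting integrals converge. By scaling, $\int_\C|\zeta-z_0|^{-1-\varepsilon}|\zeta-z|^{-1}$ is a constant multiple of $|z-z_0|^{-\varepsilon}$. It follows that
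$$
v(z)=P_{z_0}(z)+O(|z-z_0|^{k-\varepsilon}) \, ,
$$
uniformly for $z\in\Sigma'$ and $z_0\in A\cap\Sigma'$, where $P_{z_0}$ is a holomorphic polynomial of degree less than $k$.

Suppose that $z_0$ lies on a separatrix. There is then a holonomy germ $g$ fixing $z_0$ with $|g'(z_0)|\neq1$, and $v\circ g=(g')^kv$ because $v$ is basic. If $P_{z_0}$ were non-zero and vanished to order $l$ at $z_0$, we would get $g'(z_0)^l=g'(z_0)^k$ with $l<k$, which is absurd. Hence $|v(z)|\lesssim|z-z_0|^{k-\varepsilon}$. Such points $z_0$ are dense in $A$ by the definition of $J$. Consequently $|v|\lesssim\delta^{k-\varepsilon}$ near the center of the flow box.

By Lemma~\ref{height}(i), we conclude that $\|v\|\lesssim\delta^{-\varepsilon}\lesssim e^{\varepsilon h}$ near every regular point of $\partial W_j$. By compactness, the estimate holds on $Y\cap W_j$. Since $\|v\|$ is constant on leaves, Lemma~\ref{height}(iii) extends it to all of $W_j$.
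\end{proof}

The maximum principle improves this estimate. For a related statement about quasiconformal vector fields on plane domains, see Astorg \cite{Ast}.

\begin{lemma}\label{bounded}
The section $v$ descends to a smooth section of $T_{S'}^k$ with bounded hyperbolic norm, and $\db v=\mu$ on $S'$.
\end{lemma}

\begin{proof}
The section $v$ is basic, and it is smooth on each $W_j$ because $\mu$ is. By Proposition~\ref{developing}, it descends to $S'$. The support of $\mu$ in $S'$ is compact, so there is $M>0$ such that $\|v\|\leq M$ on it.

Fix $j$ such that $v\not\equiv0$ on $W_j$. For $\varepsilon>0$ small, consider the function
$$
F=\log\|v\|^2-\varepsilon h
$$
on $W_j$. By Lemmas \ref{growth} and~\ref{height}(ii), it tends to $-\infty$ at $\partial W_j$. It therefore attains its maximum at some point $q$. Suppose that $\|v(q)\|>M$. Then $v$ is holomorphic and non-zero near $q$, so $\ddb\log\|v\|^2=kR(\eta)=k\eta$ there. Hence
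$$
\Delta F(q)=k\tr\eta(q)-\varepsilon\,\Delta h(q) \, .
$$
By~(\ref{trace}) and Lemma~\ref{height}(ii), this is positive as soon as $\varepsilon$ is smaller than a constant independent of $q$. That cannot happen at a maximum. Thus $\|v(q)\|\leq M$, and
$$
\log\|v\|^2\leq\log M^2+\varepsilon\,(h-\min h)\quad\mbox{on $W_j$.}
$$
Letting $\varepsilon$ tend to zero, we obtain $\|v\|\leq M$.
\end{proof}

\begin{prop}\label{differentials}
For every $k\geq1$, we have
$$
\dim\mathcal A_{k+1}\leq\frac{(2k+1)(d-1)(d+2)}2 \, .
$$
\end{prop}

\begin{proof}
For $\mu\in\mathcal M_k$ and $\Phi\in\mathcal A_{k+1}$, the product $\mu\Phi$ is a compactly supported $(1,1)$-form on $S'$. The pairing $\int_{S'}\mu\Phi$ embeds $\mathcal A_{k+1}$ in the dual of $\mathcal M_k$. Suppose that $\mathcal B_k(\mu)=0$, and let $v$ be as in Lemma~\ref{bounded}. Then $v\Phi$ is an integrable $(1,0)$-form whose differential is $\mu\Phi$. The orbifold $S'$ is complete, so it has compactly supported cutoff functions increasing to~$1$ whose gradients tend uniformly to zero. Stokes' formula gives $\int_{S'}\mu\Phi=0$. Hence $\mathcal A_{k+1}$ embeds in the dual of $\mathcal M_k/\ker\mathcal B_k$, and the proposition follows from~(\ref{dimension}).
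\end{proof}

\begin{proof}[Proof of Theorem~A]
The metric in item~(a) was obtained, component by component, at the beginning of Section~\ref{components}. A saturated open set of regular points that meets $J$ contains a separatrix, and the contracting holonomy of this leaf preserves no continuous metric. This proves~(a). For the same reason, a transverse disc that meets $J$ intersects some leaf in an infinite set. So the domain of discontinuity lies in $\Omega$, and (b) follows from Proposition~\ref{developing}.

For (c) we use three classical facts about a Fuchsian group $\Gamma$, see \cite{Bers} and \cite{Kra}. First, the space of integrable holomorphic quadratic differentials on $\D/\Gamma$ is finite dimensional only if $\D/\Gamma$ has finite area, that is, only if it is an orbifold of finite type. Second, in this case the Riemann--Roch theorem shows that the space of integrable holomorphic $(k+1)$-differentials has dimension
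$$
\frac k{2\pi}\,{\rm Area}\,(\D/\Gamma)+O(1)\qquad\mbox{as $k\to\infty$.}
$$
Third, the area of $\D/\Gamma$ is at least $\pi/21$.

Proposition~\ref{differentials} with $k=1$ shows that each $\D/\Gamma_j$ is of finite type. Dividing the inequality of that proposition by $k$ and letting $k\to\infty$, we get ${\rm Area}\,(S')\leq2\pi(d-1)(d+2)$. Hence $n\leq42(d-1)(d+2)$. Since the finite family $W_1,\ldots,W_n$ was arbitrary, (c) follows.

Finally, suppose that a component of $\Omega$ is a disc bundle over a compact Riemann surface $S_0$ of genus $g$, the fibers being the leaves. This component lies in the domain of discontinuity, and $\eta$ descends to a metric of curvature $-1$ on $S_0$. In particular $g\geq2$. The fibers being contractible, the bundle has a smooth section. Its image is an embedded surface transverse to $\fol$, which we orient as $S_0$. Let $l\in\Z$ be its degree in $\CP^2$. Its tangent bundle is isomorphic to the restriction of $N$, and its normal bundle to the restriction of $T_\fol$. Therefore
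$$
2-2g=(d+2)\,l\qquad\mbox{and}\qquad l^2=(1-d)\,l \, .
$$
The first equation shows that $l\neq0$, so $l=1-d$ and $2g-2=(d-1)(d+2)$. Thus $g=d(d+1)/2$, and $S_0$ has area $2\pi(d-1)(d+2)$. This proves~(d).
\end{proof}

\end{document}
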